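\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{Hyperbolic Length and the Speed of Newton's Method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F10, 65H04, 30F45}

\begin{document}

\begin{abstract}
Let $p$ be a polynomial of degree $d$ whose roots lie in the unit disc. We show
that Newton's method, started from a fixed set of $O(d\log^2d)$ points, reaches
all of the roots to within $\eps$ along $d$ orbits that together take at most
$(1+o(1))\,d^2\log(40/\eps)$ steps. The order of this bound is best possible,
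and so is its leading constant as $\eps\to0$. The previous worst-case bound was
of order $d^4\log^2d$ for fixed $\eps$. The proof applies a length--area
inequality from hyperbolic geometry to the logarithm of the Newton step.
\end{abstract}

\maketitle

\section{Introduction}

Let $\PP_d$, where $d\geqslant2$, be the class of monic complex polynomials of
degree $d$ whose roots lie in the closure of the unit disc $\D$. For $p$ in
$\PP_d$, Newton's method is the iteration of the rational map
\[
N(z)=z-v(z),\qquad v(z)=\frac{p(z)}{p'(z)}.
\]
We want to know how many steps this method needs, in the worst case, to find
every root of $p$. If the orbit of $w$ converges to a root $\alpha$, we write
$n(w,\alpha,\eps)$ for the least $n$ such that $|N^m(w)-\alpha|\leqslant\eps$
for all $m\geqslant n$. Throughout, $0<\eps\leqslant\frac12$, and $C$ denotes a
positive absolute constant that may change from line to line.

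Close to a simple root the convergence is quadratic, so the difficulty is a
global one. An orbit that comes near a zero of $p'$ is thrown far away, and
there may be open sets of points whose orbits find no root at all. The analysis
of efficiency that began with Smale \cite{Smale} usually avoids these problems
by shortening the steps (see, for example, \cite{KMS}). For the unmodified
method, the following result says where to begin.

\begin{known}
For each $d$ there is a set of $O(d\log^2d)$ points outside $\D$ such that, for
every $p$ in $\PP_d$, each root of $p$ attracts at least one of these points.
\end{known}

Theorem A is due to Hubbard, Schleicher and Sutherland \cite{HSS}, and it gives
no information about the number of steps. Schleicher first obtained a bound
that is exponential in $d$ \cite{Sch1}, and later a polynomial bound. In the
next two statements, the \emph{total} is the sum of the numbers
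$n(w,\alpha,\eps)$ over the roots $\alpha$, with one suitable starting point
$w$ chosen for each root.

\begin{known}
The set in Theorem A can be chosen so that, for every $p$ in $\PP_d$, the total
is $O\big(d^4\log^2d+d^3\log^2d\,\log(1/\eps)\big)$.
\end{known}

\begin{known}
If the roots are independent and uniformly distributed in $\D$ then, with
probability tending to one, the total is
$O\big(d^2\log^4d+d\log\log(2/\eps)\big)$.
\end{known}

Theorem B is due to Schleicher (see \cite{Sch2}, and the account of it in
\cite{BAS}), and Theorem C to Bilarev, Aspenberg and Schleicher \cite{BAS}. We
know of no improvement of either. They are to be compared with the following
simple lower bound.

\begin{example}\label{ex}
Suppose that the roots of $p$ lie in $\{|z|\leqslant\eta\}$, and that
$|z|>\eta$. The map $a\mapsto1/(z-a)$ takes this disc onto a convex set, and
$p'(z)/(d\,p(z))$ is an average of points of that set. Thus
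\begin{equation}\label{laguerre}
v(z)=(z-a)/d\qquad\text{for some $a$ with }|a|\leqslant\eta,
\end{equation}
and so $|N(z)|+\eta\geqslant(1-1/d)(|z|+\eta)$. Now let $|w|\geqslant2$. Taking
$\eta=1$, we see that $n(w,\alpha,\eps)\geqslant(d-1)\log\frac65$ for every $p$
in $\PP_d$. If the roots are distinct but lie within $\eps/2$ of the origin, we
may take $\eta=\eps/2$, and then $n(w,\alpha,\eps)\geqslant(d-1)\log(1/\eps)$.
For these polynomials the total is at least $d(d-1)\log(1/\eps)$.
\end{example}

The order of the worst case has therefore been known only to lie between $d^2$
and about $d^4$. We shall show that Example \ref{ex} already displays the worst
behaviour. Let
\begin{equation}\label{grid}
\tau=\log(144d),\qquad
S_d=\Big\{w=\frac{j+ik}{4d\tau}:\ j,k\in\mathbb{Z},\
\big||w|-3\big|\leqslant\frac2d\Big\}.
\end{equation}
The set $S_d$ has $O(d\log^2d)$ points, and they all satisfy
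$2\leqslant|w|\leqslant4$.

\begin{theorem}\label{main}
Suppose that $p$ is in $\PP_d$, with roots $\alpha_1,\ldots,\alpha_d$ listed
according to multiplicity. Then there are distinct points $w_1,\ldots,w_d$ of
$S_d$ whose orbits converge to $\alpha_1,\ldots,\alpha_d$, respectively, and
for every $\eps$ the numbers $n_j=n(w_j,\alpha_j,\eps)$ satisfy
\begin{equation}\label{total}
\sum_{j=1}^d n_j\ \leqslant\
\Big(1+\frac{C\log^3d}{\sqrt d}\Big)\,d^2\log\frac{40}{\eps}
\end{equation}
and
\begin{equation}\label{each}
\max_j\, n_j\ \leqslant\ Cd\Big(\log\frac1\eps+\log^6d\Big).
\end{equation}
\end{theorem}

Thus the worst-case total lies between two constant multiples of
$d^2\log(1/\eps)$, and it is asymptotic to $d^2\log(1/\eps)$ as $d\to\infty$
and $\eps\to0$. The bound \eqref{each} matters because we do not know in
advance which points of $S_d$ will succeed; it tells us when every orbit may be
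stopped. For simple roots we also have a bound that reflects quadratic
convergence, and this removes the factor $\log^4d$ from Theorem C.

\begin{theorem}\label{simple}
Suppose that the roots of $p$ are simple, and put
$\sigma=\min_{i\neq j}|\alpha_i-\alpha_j|$ and
$\Delta=\prod_{i\neq j}|\alpha_i-\alpha_j|$. Then the points in Theorem
\ref{main} can be chosen so that, in addition,
\[
\sum_{j=1}^d n_j\ \leqslant\
C\Big(d^2+\log^+\frac1\Delta+d\log^4d\,\log^+\frac1\sigma\Big)
+d\log_2\log_2\frac1\eps.
\]
If the roots are independent and uniformly distributed in $\D$, the expected
value of the right-hand side is at most $Cd^2+d\log_2\log_2(1/\eps)$.
\end{theorem}

Our method comes from the work of Beardon and Carne \cite{BC} on the lengths of
images of arcs. They measure the derivative of an analytic function $F$ against
the hyperbolic density $\lambda$ of its domain, and regard $|F'|/\lambda$ as
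the basic quantity. Its square integrates to an area, while its integral along
a curve is a length. This leads to the following local form
\cite[Theorem 4.1]{BC} of a theorem of Keogh \cite{Keogh}.

\begin{known}
Let $F$ be analytic in $\D$, let $\gamma$ be a geodesic segment of hyperbolic
length $\ell$, and let $A$ be the area, with multiplicity, of the image of the
set of points within hyperbolic distance one of $\gamma$. Then $F(\gamma)$ has
Euclidean length at most $C\sqrt{A\ell}$.
\end{known}

Here is the connection with Newton's method. Since $(\log p)'=1/v$, a step from
$z$ to $z-v(z)$ would lower $\log p$ by exactly one if $v$ were constant along
the way. The error is controlled by the variation of $\log v$ during the step.
We therefore use the idea of Theorem D in the immediate basin of a root, with
$F=\log v$. As $v$ is a rational function of degree $d$, the relevant area is
only $d$ times a logarithmic factor, and this is so even when all of the basins
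are taken together. \emph{After $n$ steps the expected fall in $\log|p|$ is
$n$, whereas the accumulated error grows only like $\sqrt n$.} The available
fall is about $d\log(1/\eps)$, and this bounds $n$.

Hyperbolic geometry and area have been used in this problem before. The
analysis of a basin by means of a Blaschke product is taken from \cite{HSS}.
The choice of an orbit whose hyperbolic steps are $O(\log d)$ is due to
Schleicher \cite{Sch2}, as is the idea that each step of such an orbit uses up
some area. He works with the Euclidean area of the basin itself. The use of
$\log|p|$ as a clock is familiar from the damped methods in \cite{Smale,KMS}.
What is new here is the use of the area of the image under $\log v$ to show
that this clock also keeps time for the undamped method.

Section 2 collects what we need about the hyperbolic metric of a basin, and in
Section 3 we select the starting points. Section 4 contains the length--area
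inequality and its consequence for $\log|p|$, and in Section 5 we estimate the
area that appears in it. We prove Theorem \ref{main} for simple roots in
Section 6 and for multiple roots in Section 7, and Theorem \ref{simple} in
Section 8. Section 9 discusses the cost of following all of the orbits. Two
elementary lemmas are proved in the Appendix. Theorems A--D are not assumed in
any of the proofs.

\section{The hyperbolic metric on an immediate basin}

Except in Sections 7 and 9, we assume from now on that the roots of $p$ are
simple. Then $N$ and $v$ have degree $d$, and $N'(\alpha)=0$ at each root
$\alpha$. The \emph{immediate basin} $U$ of $\alpha$ is the component that
contains $\alpha$ of the open set of points whose orbits converge to $\alpha$.
Different roots have disjoint basins, $U\subset\C$, and $N$ is a proper map of
$U$ onto itself. In particular, $v$ is analytic in $U$ and vanishes there only
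at $\alpha$. We shall use the theorem of Przytycki \cite{Prz} (see also
\cite{Shi}) that \emph{the immediate basin of a root of a polynomial under
Newton's method is simply connected}.

Let $\psi$ be a conformal map of $\D$ onto $U$ with $\psi(0)=\alpha$. It
carries the metric $2|d\zeta|/(1-|\zeta|^2)$ to the hyperbolic metric
$\lambda(z)|dz|$ of $U$. We write $\rho$ for the hyperbolic distance in $U$,
and $\delta(z)$ for the Euclidean distance from $z$ to $\partial U$. The lemma
of Schwarz and the theorem of Koebe give
\begin{equation}\label{koebe}
\frac1{2\delta(z)}\leqslant\lambda(z)\leqslant\frac2{\delta(z)},
\end{equation}
and we also have
\begin{equation}\label{dist}
\delta(z)\tanh\tfrac12\rho(z,w)\ \leqslant\ |z-w|\ \leqslant\
\delta(z)\big(e^{2\rho(z,w)}-1\big).
\end{equation}
The first inequality in \eqref{dist} follows by comparing $U$ with the disc of
centre $z$ and radius $\delta(z)$. The second follows by integrating
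\eqref{koebe}, because $\delta\leqslant\delta(z)+s$ at the point reached after
a Euclidean length $s$ on any path from $z$. As $U$ omits the other roots,
$\delta(z)\leqslant|z|+1$.

The map $B=\psi^{-1}\circ N\circ\psi$ is a Blaschke product of degree at most
$d$ with $B(0)=B'(0)=0$, so that $|B(\zeta)|\leqslant|\zeta|^2$. In terms of
$h(z)=\rho(\alpha,z)$, this says that $h(N(z))\leqslant\log\cosh h(z)$. Hence
\begin{equation}\label{fall}
h(N(z))\leqslant h(z)\ \text{ always},\qquad
h(N(z))\leqslant h(z)-\tfrac12\ \text{ if }h(z)\geqslant1.
\end{equation}

\begin{lemma}\label{basic}
Let $z$ be a point of $U$ with $h(z)\geqslant1$. Then
\begin{enumerate}
\item[(i)] $\delta(z)\leqslant4|z-\beta|$ for every root $\beta$;
\item[(ii)] $|p'(z)/p(z)|\leqslant9\lambda(z)$;
\item[(iii)] if $h(z)=2$ and $h(w)\leqslant2+s$, where $s\geqslant0$, then
$|p(w)|\leqslant Ce^{9s}|p(z)|$.
\end{enumerate}
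\end{lemma}

\begin{proof}
If $\beta\neq\alpha$, then $\beta\notin U$ and (i) is clear. By \eqref{dist},
$|z-\alpha|\geqslant\delta(\alpha)/3$, so that
$\delta(z)\leqslant\delta(\alpha)+|z-\alpha|\leqslant4|z-\alpha|$. This proves
(i). By \eqref{fall}, $\rho(z,N(z))\geqslant\frac12$, and then \eqref{koebe}
and \eqref{dist} give
$|v(z)|\geqslant\delta(z)\tanh\frac14\geqslant1/(9\lambda(z))$, which is (ii).
For (iii), integrate (ii) along the circle $h=2$, whose hyperbolic length is
$2\pi\sinh2$, and then radially out to the circle $h=2+s$. The maximum
principle gives the result inside this circle.
\end{proof}

Once an orbit is hyperbolically near to $\alpha$ it converges very quickly.

\begin{lemma}\label{end}
If $z\in U$ and $h(z)\leqslant2+\tau$, then
$n(z,\alpha,\eps)\leqslant C\tau+\log_2\log_2(1/\eps)$.
\end{lemma}

\begin{proof}
By \eqref{fall}, after at most $2\tau+3$ steps we have $h\leqslant1$, and so
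$\zeta=\psi^{-1}(N^m(z))$ satisfies $|\zeta|<\frac12$. After $k$ further steps,
$|\zeta|\leqslant2^{-2^k}$. As $|\psi'(0)|\leqslant4\delta(\alpha)\leqslant8$,
the growth theorem for univalent functions gives
$|\psi(\zeta)-\alpha|\leqslant32|\zeta|$. This is at most $\eps$ when
$k\geqslant\log_2\log_2(1/\eps)+3$.
\end{proof}

\section{The starting points}

We need a version of Theorem A in which the first step is hyperbolically short.
A result of this kind, with a more economical set of points, is in \cite{Sch2}.
As we are not concerned with the constant in the number of points, we can give
a brief proof. It rests on the next lemma, which is proved in the Appendix.

\begin{lemma}\label{blaschke}
Let $B$ be a Blaschke product of degree at most $d$ with $B(0)=B'(0)=0$. Then
there is a radius of $\D$ on which the hyperbolic distance from $\zeta$ to
$B(\zeta)$ is at most $\log(16d)$.
\end{lemma}

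\begin{theorem}\label{start}
The immediate basin $U$ of each root contains a point $z_0$ of $S_d$ with
$\rho(z_0,N(z_0))\leqslant\tau$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the image under $\psi$ of the radius given by Lemma
\ref{blaschke}. By \eqref{dist}, $|v(z)|\leqslant(16d)^2\delta(z)$ on $\Gamma$.
If $\Gamma$ were bounded it would accumulate at a finite point of $\partial U$,
and $v$ would vanish there. This is impossible, because each root is an
interior point of its own basin. Thus $\Gamma$ contains a point $z$ with
$|z|=3$, and $|z-N(z)|\geqslant2/d$ by \eqref{laguerre}.

Consider the geodesic segment from $z$ to $N(z)$. Its initial arc of Euclidean
length $1/d$ has hyperbolic length at most $\tau$, so it contains a point $z'$
with $\lambda(z')\leqslant d\tau$. By \eqref{koebe},
$\delta(z')\geqslant1/(2d\tau)$. The Schwarz--Pick lemma shows that
\[
\rho(z',N(z'))\leqslant\rho(z',N(z))+\rho(z,z')=\rho(z,N(z))\leqslant\log(16d).
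\]
There is a point $z_0$ of $S_d$ with
$|z_0-z'|\leqslant1/(4d\tau)\leqslant\frac12\delta(z')$. Then $z_0\in U$ and
$\rho(z_0,z')\leqslant\log3$, so that
$\rho(z_0,N(z_0))\leqslant\log(16d)+2\log3=\tau$.
\end{proof}

We fix such a point $z_0$ for each root, and embed its orbit in a curve. For
$0\leqslant t\leqslant1$, let $\gamma(t)$ run along the geodesic from $z_0$ to
$N(z_0)$ at constant hyperbolic speed, and extend $\gamma$ to $[0,\infty)$ by
the rule
\[
\gamma(t+1)=N(\gamma(t)).
\]
Then $\gamma(n)=N^n(z_0)$, and $\gamma(t)\to\alpha$ as $t\to\infty$. By the
Schwarz--Pick lemma, \emph{the hyperbolic speed of $\gamma$ never exceeds
$\tau$}.

Let $T_1$ be the least $t\geqslant0$ with $h(\gamma(t))\leqslant2$. The bound
on the speed, with \eqref{fall}, shows that $h(\gamma(t))\leqslant2+\tau$ for
all $t\geqslant T_1$. It follows from Lemma \ref{end} that
\begin{equation}\label{T1}
n(z_0,\alpha,\eps)\leqslant T_1+C\tau+\log_2\log_2(1/\eps).
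\end{equation}

\section{A length--area inequality along an orbit}

Suppose that $0<T\leqslant T_1$. Let $Q(t)$ be the open hyperbolic disc in $U$
with centre $\gamma(t)$ and radius one, and put
\begin{equation}\label{WA}
W=\bigcup_{0\leqslant t\leqslant T}Q(t),\qquad
A=\iint_W\Big|\frac{v'(z)}{v(z)}\Big|^2dx\,dy.
\end{equation}
Note that $h>1$ on $W$, so that $v$ has no zeros there. When $T=0$ we take $W$
to be empty and $A=0$.

The next result is the form of Theorem D that we need. The curve $\gamma$ is
not a geodesic, but \eqref{fall} prevents it from lingering anywhere, and this
is enough. The proof follows the argument with overlapping discs in
\cite[Section 6]{BC}.

\begin{theorem}\label{LA}
In the notation above,
\[
\int_0^T\Big|\frac{v'(\gamma(t))}{v(\gamma(t))}\Big|\,|\gamma'(t)|\,dt
\ \leqslant\ 2\tau\sqrt{AT}.
\]
\end{theorem}

\begin{proof}
Let $\Lambda=|v'/v|/\lambda$; this is the factor by which $\log v$ converts
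hyperbolic length into Euclidean length. Take a conformal map $\phi$ of $\D$
onto $U$ with $\phi(0)=\gamma(t)$. It maps the disc $|\zeta|<r=\tanh\frac12$
onto $Q(t)$, and $G=\log(v\circ\phi)$ has an analytic branch on this disc. The
mean value inequality for $|G'|^2$ gives
\[
\Lambda(\gamma(t))^2=\frac{|G'(0)|^2}{4}
\leqslant\frac1{4\pi r^2}\iint_{Q(t)}\Big|\frac{v'}{v}\Big|^2dx\,dy
\leqslant\iint_{Q(t)}\Big|\frac{v'}{v}\Big|^2dx\,dy.
\]

Now fix $z$ in $W$ and $s$ in $[0,1)$, and consider the integers $n\geqslant0$
with $s+n\leqslant T$. If $z\in Q(s+n)$, then $|h(\gamma(s+n))-h(z)|<1$. By
\eqref{fall}, this happens for at most four values of $n$. Hence the set of $t$
in $[0,T]$ with $z\in Q(t)$ has measure at most $4$, and Fubini's theorem gives
\[
\int_0^T\Lambda(\gamma(t))^2\,dt\leqslant4A.
\]
The integral in the theorem is at most $\tau\int_0^T\Lambda(\gamma(t))\,dt$,
and the Cauchy--Schwarz inequality completes the proof.
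\end{proof}

We can now compare the number of steps with the fall in $\log|p|$.

\begin{theorem}\label{clock}
If $0\leqslant T\leqslant T_1$, then
\[
\left|\,T-\log\frac{|p(z_0)|}{|p(\gamma(T))|}\,\right|
\ \leqslant\ 36\,\tau^2\sqrt{AT}+10\,\tau.
\]
\end{theorem}

\begin{proof}
We may assume that $T>0$. For an integer $n\geqslant0$ with $n+1\leqslant T$,
let $\gamma_n$ be the restriction of $\gamma$ to $[n,n+1]$. Write
$z_n=\gamma(n)$, and
\[
E_n=\int_{\gamma_n}\Big|\frac{v'}{v}\Big|\,|dz|,\qquad
I_n=1+\int_{\gamma_n}\frac{dz}{v(z)}.
\]
The real part of $I_n$ is $1+\log|p(z_{n+1})/p(z_n)|$. By Lemma
\ref{basic}(ii),
\begin{equation}\label{nine}
\int_{\gamma_n}\frac{|dz|}{|v(z)|}\leqslant9\tau.
\end{equation}
As $z_{n+1}-z_n=-v(z_n)$, we have
\[
I_n=\int_{\gamma_n}\Big(1-\frac{v(z)}{v(z_n)}\Big)\frac{dz}{v(z)}.
\]
If $E_n\leqslant1$, then $|1-v(z)/v(z_n)|\leqslant e^{E_n}-1\leqslant2E_n$ on
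$\gamma_n$, and \eqref{nine} gives $|I_n|\leqslant18\tau E_n$. If $E_n>1$, the
same bound holds because $|I_n|\leqslant1+9\tau$. By Theorem \ref{LA}, then,
$\sum|I_n|\leqslant36\tau^2\sqrt{AT}$. The remaining interval
$[\lfloor T\rfloor,T]$ has length less than one, and $\log|p|$ changes by at
most $9\tau$ along it. Adding these contributions gives the result.
\end{proof}

\section{Estimates of the area}

If $g$ is a rational function of degree at most $k$, then it takes no value
more than $k$ times (unless it is constant), and a change of variable gives
\begin{equation}\label{degree}
\iint_{\{a\leqslant|g|\leqslant b\}}\Big|\frac{g'}{g}\Big|^2dx\,dy
\ \leqslant\ 2\pi k\log\frac ba.
\end{equation}
To use this we need bounds for $|v|$ on $W$. The danger is that $\gamma$ might
descend deep into a cluster of roots and then come out again. We shall exclude
this by means of the following notion. An open Euclidean disc $D$ is a
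\emph{trap} if $N(\partial D)\subset D$. We do not require that
$N(D)\subset D$; indeed, $N$ may have poles in $D$. For example,
\eqref{laguerre} shows that $\{|z|<5\}$ is a trap. The next lemma, whose proof
is in the Appendix, provides many more.

\begin{lemma}\label{trap}
For each root $\beta$, and each $R>0$, there is a trap with centre $\beta$
whose radius $r$ satisfies $Re^{-2\tau^2}<r<R$.
\end{lemma}

The curve $\gamma$ cannot leave a trap for long.

\begin{lemma}\label{return}
Suppose that $D$ is a trap and that $\gamma(t_0)\in\overline D$. Then for each
$t\geqslant t_0$ there is some $s\geqslant t_0$ with $t-1\leqslant s\leqslant t$
and $\gamma(s)\in\overline D$. In particular, $\alpha\in\overline D$.
\end{lemma}

\begin{proof}
Let $s$ be the last time in $[t_0,t]$ at which $\gamma$ is in $\overline D$. If
$s<t-1$, then $\gamma(s)\in\partial D$, so that
$\gamma(s+1)=N(\gamma(s))\in D$, contrary to the choice of $s$. The last
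statement follows on letting $t\to\infty$.
\end{proof}

Let $\beta$ be a root other than $\alpha$, and apply these two lemmas with
$R=e^{2\tau^2}|\gamma(t)-\beta|$. The trap contains $\gamma(t)$, and so its
closure contains $\alpha$. Thus
\begin{equation}\label{apart}
|\alpha-\beta|\leqslant e^{2\tau^2}|\gamma(t)-\beta|
\qquad\text{for every root $\beta$ and all $t\geqslant0$},
\end{equation}
the case $\beta=\alpha$ being trivial.

\begin{theorem}\label{area}
Let $0<\kappa\leqslant1$. For each root $\alpha_j$, let $W_j$ and $A_j$ be
defined by \eqref{WA}, using the curve $\gamma$ of that root and a time
$T\leqslant T_1$ that may depend on $j$. Suppose that, whenever $T>0$, we have
$|\gamma(t)-\alpha_j|\geqslant\kappa$ on $[0,T]$. Then
\[
\max_jA_j\leqslant C\Big(d\tau^2+\log\frac1\kappa\Big),\qquad
\sum_{j=1}^dA_j\leqslant Cd\Big(\tau^2+\log\frac1\kappa\Big).
\]
\end{theorem}

\begin{proof}
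Fix a root $\alpha$ for which $T>0$, and let $z\in Q(t)$, where
$0\leqslant t\leqslant T$. By \eqref{dist} and Lemma \ref{basic}(i), every root
$\beta$ satisfies
\begin{equation}\label{27}
|\gamma(t)-\beta|\leqslant|z-\beta|+(e^2-1)\delta(z)\leqslant27|z-\beta|.
\end{equation}
In particular, $|z-\alpha|\geqslant\kappa/27$. Next, the trap $\{|z|<5\}$
contains $z_0$, so Lemma \ref{return} gives a point $w$ of $U$ with
$|w|\leqslant5$ and $\rho(w,z)\leqslant\tau+1$. As $\delta(w)\leqslant6$, we
deduce from \eqref{dist} that
\begin{equation}\label{zrange}
\kappa/27\leqslant|z-\alpha|\leqslant Ce^{2\tau}.
\end{equation}

Now consider the rational function
\[
q(z)=\frac{z-\alpha}{v(z)}=\sum_\beta\frac{z-\alpha}{z-\beta},
\]
which has degree less than $d$. By \eqref{apart} and \eqref{27}, each term in
the sum has modulus at most $28e^{2\tau^2}$. On the other hand,
$\rho(z,N(z))\leqslant\tau+2$, so that
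$|v(z)|\leqslant e^{2\tau+4}\delta(z)\leqslant4e^{2\tau+4}|z-\alpha|$. Thus
\begin{equation}\label{qrange}
e^{-C\tau}\leqslant|q(z)|\leqslant e^{C\tau^2}.
\end{equation}

As $|v'/v|^2\leqslant2|z-\alpha|^{-2}+2|q'/q|^2$, the first inequality in the
theorem follows on applying \eqref{degree} to $z-\alpha$ and to $q$. For the
second, \eqref{zrange} and \eqref{qrange} show that
$\kappa e^{-C\tau^2}\leqslant|v|\leqslant e^{C\tau}$ on every $W_j$. These sets
lie in different basins, so they are disjoint, and a single application of
\eqref{degree} to $v$ bounds the sum of the $A_j$.
\end{proof}

\section{A proof of Theorem \ref{main} for simple roots}

We take $w_j$ to be the point given by Theorem \ref{start} for the root
$\alpha_j$. These points are distinct, and they do not depend on $\eps$. Put
$L=\log(40/\eps)$, and consider one root $\alpha$, with its starting point
$z_0$ and its curve $\gamma$.

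First we choose a circle about $\alpha$ on which $p$ is not too small. By
Chebyshev's theorem, a real monic polynomial of degree $d$ has modulus at least
$(l/4)^d$ somewhere on any closed interval of length $l$. We apply this to
$\prod_\beta(x-|\beta-\alpha|)$, and find a number $r^*$ in $[\eps/2,\eps]$
such that
\begin{equation}\label{cheb}
|p(z)|\geqslant(\eps/8)^d\qquad\text{when }|z-\alpha|=r^*.
\end{equation}
As $|z_0-\alpha|\geqslant1$ and $\gamma(t)\to\alpha$, there is a \emph{last}
time $T_2$ at which $\gamma$ meets this circle. After this time $\gamma$ stays
inside the circle. Let $T=\min(T_1,T_2)$. Using \eqref{T1} if $T=T_1$, we see
that in either case
\begin{equation}\label{nT}
n(z_0,\alpha,\eps)\leqslant T+C\tau+\log_2\log_2(1/\eps).
\end{equation}

Suppose for the moment that $T>0$. We claim that
\begin{equation}\label{depth}
|\gamma(t)-\alpha|\geqslant\kappa\quad\text{on }[0,T],\qquad\text{where }\
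\kappa=\tfrac1{12}\,\eps\,e^{-2\tau-2\tau^2}.
\end{equation}
By Lemma \ref{trap} there is a trap $D$ with centre $\alpha$ and radius $r$,
where $\kappa<r<\frac1{12}\eps e^{-2\tau}$. If \eqref{depth} fails, then
$\gamma(t)\in D$ for some $t\leqslant T$, and $\delta(\gamma(t))\leqslant4r$ by
Lemma \ref{basic}(i). Lemma \ref{return} gives a time $s$ in $[T_2-1,T_2]$ with
$\gamma(s)\in\overline D$. Then $\delta(\gamma(s))\leqslant6r$, and
\eqref{dist} shows that
\[
r^*=|\gamma(T_2)-\alpha|\leqslant r+6r(e^{2\tau}-1)<\eps/2.
\]
This contradiction proves \eqref{depth}.

Next we show that
\begin{equation}\label{plow}
|p(\gamma(T))|\geqslant(\eps/8)^de^{-C\tau}.
\end{equation}
If $T=T_2$, this follows from \eqref{cheb}. If $0<T=T_1<T_2$, then
$h(\gamma(T))=2$ and $h(\gamma(T_2))\leqslant2+\tau$, so it follows from
\eqref{cheb} and Lemma \ref{basic}(iii).

As $|p(z_0)|\leqslant5^d$, Theorem \ref{clock} and \eqref{plow} now give
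\[
T\leqslant H+36\tau^2\sqrt{AT},\qquad\text{where }H=dL+C\tau.
\]
An inequality $T\leqslant H+b\sqrt T$ implies that
$\sqrt T\leqslant\sqrt H+b$, and hence that $T\leqslant H+b\sqrt H+b^2$. The
last bound is also true when $T=0$. We have $H\leqslant CdL$, so \eqref{nT}
shows that, for every $j$,
\begin{equation}\label{nj}
n_j\leqslant dL+C\tau^2\sqrt{dLA_j}+C\tau^4A_j+C\tau L.
\end{equation}

It remains to insert the bounds of Theorem \ref{area}, which applies because of
\eqref{depth}. Here $\log(1/\kappa)\leqslant C(\tau^2+L)$. First,
$A_j\leqslant C(d\tau^2+L)$. As $\tau^4\leqslant Cd$, this gives
\[
n_j\leqslant C(dL+\tau^4A_j)\leqslant Cd(L+\tau^6),
\]
which is \eqref{each}. Secondly, $\sum A_j\leqslant Cd\tau^2L$, and so
$\sum\sqrt{A_j}\leqslant Cd\tau\sqrt L$ by the Cauchy--Schwarz inequality.
Summing \eqref{nj}, we obtain
\[
\sum_{j=1}^dn_j\leqslant d^2L+C\tau^3d^{3/2}L+C\tau^6dL.
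\]
As $\tau^3\leqslant C\sqrt d$ and $\tau\leqslant C\log d$, this is
\eqref{total}. \qed

\section{Multiple roots}

The bounds just proved do not depend on the distances between the roots, and
this allows us to pass to a limit. Let $p$ be any polynomial in $\PP_d$, and
choose $p_k$ in $\PP_d$ with simple roots $\alpha_{j,k}$ such that
$\alpha_{j,k}\to\alpha_j$ as $k\to\infty$. As $S_d$ is finite, we may assume
that the distinct starting points $w_1,\ldots,w_d$ used for $p_k$ in Section 6
are the same for all $k$. The Newton maps $N_k=(zp_k'-p_k)/p_k'$ converge to
$N$, in the spherical metric, uniformly on each compact subset of the sphere
that contains no root of $p$. Hence $N_k^m(w_j)\to N^m(w_j)$ for all $m$ up to
and including the first value, if there is one, for which $N^m(w_j)$ is a root
of $p$.

Suppose that there is such a first value $m$, and that $N^m(w_j)=\alpha_i$. By
\eqref{apart},
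\[
|\alpha_{j,k}-\alpha_{i,k}|\leqslant
e^{2\tau^2}\,|N_k^m(w_j)-\alpha_{i,k}|\to0,
\]
so that $\alpha_i=\alpha_j$. Thus the orbit of $w_j$ under $N$ either is the
limit of the orbits under $N_k$ at every step, or is their limit until it lands
on $\alpha_j$, where it then remains.

Now fix $\eps$. The integers $n_j$ for $p_k$ are bounded by \eqref{each}, so on
a further subsequence they do not depend on $k$. It follows that
$|N^m(w_j)-\alpha_j|\leqslant\eps$ for all $m\geqslant n_j$. As $\eps$ is
arbitrary, the orbit of $w_j$ converges to $\alpha_j$, and \eqref{total} and
\eqref{each} hold for $p$. The proof of Theorem \ref{main} is now complete.
\qed

\section{A refinement for separated roots}

To prove Theorem \ref{simple} we use the same orbits as in Section 6, but we
take $T=T_1$ for each root, so that $T$ no longer depends on $\eps$.

\begin{proof}[Proof of Theorem \ref{simple}]
Let $\alpha$ be a root, and let $q$ be the function in the proof of Theorem
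\ref{area}. If $|z-\alpha|\leqslant\sigma/(4d)$, then
$|q(z)-1|\leqslant(d-1)/(4d-1)<\frac14$, and so
\[
|N(z)-\alpha|=|z-\alpha|\,|1-1/q(z)|\leqslant\tfrac13|z-\alpha|.
\]
Thus $\delta(\alpha)\geqslant\sigma/(4d)$. Put $\kappa=\sigma/(8d)$. By
\eqref{dist}, we have $h\leqslant\log3<2$ on the disc
$|z-\alpha|\leqslant\kappa$. Theorem \ref{area} therefore applies with this
$\kappa$, and gives
\[
\sum_jA_j\leqslant Cd\big(\tau^2+\log^+(1/\sigma)\big).
\]

If $T_1>0$, then $h(\gamma(T_1))=2$. Lemma \ref{basic}(iii) and Cauchy's
inequality on the same disc show that
$\kappa|p'(\alpha)|\leqslant C|p(\gamma(T_1))|$. We use this in Theorem
\ref{clock}, together with the inequality
$36\tau^2\sqrt{AT_1}\leqslant\frac12T_1+C\tau^4A$, and obtain
\[
T_1\leqslant2\log\frac{5^d}{\sigma|p'(\alpha)|}+C\tau+C\tau^4A.
\]
This is also true when $T_1=0$, because $\sigma|p'(\alpha)|\leqslant2^d$. Now
sum over the roots. As $\prod_j|p'(\alpha_j)|=\Delta$ and
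$\tau^6\leqslant Cd$, the stated bound follows from \eqref{T1}.

Finally, suppose that the roots are independent and uniformly distributed in
$\D$. For $i\neq j$ the probability that $|\alpha_i-\alpha_j|<e^{-u}$ is at
most $e^{-2u}$, and so the probability that $\sigma<e^{-u}$ is at most
$\min(1,d^2e^{-2u})$. Integrating over $u>0$, we find that $\log^+(1/\Delta)$
has expected value at most $\frac12d^2$, and that $\log^+(1/\sigma)$ has
expected value at most $\log d+\frac12$. This completes the proof.
\end{proof}

By the first part of Example \ref{ex}, the term $d^2$ in Theorem \ref{simple}
is needed for every polynomial.

\section{Concluding remarks}

Like Theorems B and C, the bound \eqref{total} counts only the $d$ successful
orbits. The bound \eqref{each} allows us to count all of them. Apply Newton's
method $Cd(\log(1/\eps)+\log^6d)$ times to every point of $S_d$, with $C$ so
large that \eqref{each} guarantees the precision $\eps/(2d)$. Keep only those
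final points $z$ for which $|z-N(z)|\leqslant\eps/d$. The successful orbits
pass this test, so every root is within $\eps$ of a point that is kept.
Conversely, the distance from any $z$ to the nearest root is at most $d|v(z)|$,
so every point that is kept is within $\eps$ of a root. Thus \emph{for every
$p$ in $\PP_d$, the set of roots is determined to within Hausdorff distance
$\eps$ by}
\[
O\Big(d^2\log^2d\,\Big(\log\frac1\eps+\log^6d\Big)\Big)
\]
\emph{steps of Newton's method in all}. We have assumed exact arithmetic
throughout, and these are statements about Newton's method only; algorithms of
other kinds have a smaller arithmetic cost (see \cite{Pan}).

For small $\eps$, nothing substantial is gained by allowing starting points
inside the disc. Given any $M$ points, a comparison of areas gives a point $c$
with $|c|\leqslant\frac12$ whose distance from each of them is at least
$1/(3\sqrt M)$. If the roots lie within $\eps/2$ of $c$, the argument of
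Example \ref{ex} shows that each orbit needs at least
$(d-1)\log\big(1/(6\eps\sqrt M)\big)$ steps.

The bound \eqref{each} has the correct order when
$\log(1/\eps)\geqslant\log^6d$. We do not know whether the term $\log^6d$ can
be removed from it.

\appendix
\section{Blaschke products and traps}

It remains to prove Lemmas \ref{blaschke} and \ref{trap}. The first proof
begins with the estimate from \cite{HSS} for the multiplier at a boundary fixed
point.

\begin{proof}[Proof of Lemma \ref{blaschke}]
The function $b(\zeta)=B(\zeta)/\zeta$ is a Blaschke product of degree $k$,
where $1\leqslant k\leqslant d-1$, and $b(0)=0$, $b(\infty)=\infty$. It takes
the value $1$ at $k$ distinct points $\xi_1,\ldots,\xi_k$ of the unit circle,
and $\xi_jb'(\xi_j)>0$ for each $j$. Putting $\zeta=0$ in the expansion
\[
\frac1{1-b(\zeta)}=\sum_{j=1}^k\frac1{b'(\xi_j)(\xi_j-\zeta)},
\]
we see that $\xi_jb'(\xi_j)\leqslant k$ for some $j$. After conjugating $B$ by
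a rotation we may assume that this $\xi_j$ is $1$. Then $B(1)=1$ and
$0<B'(1)\leqslant k+1\leqslant d$.

Let $0\leqslant r<1$ and $w=B(r)$. Then $|w|\leqslant r$, and Julia's lemma
\cite[Section 1-4]{Ahlfors} gives
\[
\frac{|1-w|^2}{1-|w|^2}\leqslant d\,\frac{(1-r)^2}{1-r^2}.
\]
As $|1-rw|\leqslant(1-r)+|1-w|$, the hyperbolic distance $x$ from $r$ to $w$
satisfies
\[
\cosh\frac x2=\frac{|1-rw|}{\sqrt{(1-r^2)(1-|w|^2)}}
\leqslant\frac{1+\sqrt d}{1+r}\leqslant2\sqrt d.
\]
Hence $e^x\leqslant16d$.
\end{proof}

In the second proof the radius is selected by the device of P\'olya peaks,
which is familiar from the theory of entire functions.

\begin{proof}[Proof of Lemma \ref{trap}]
After a translation we may assume that $\beta=0$. Label the roots so that their
moduli satisfy $0=a_1\leqslant a_2\leqslant\cdots\leqslant a_d$, and let
$\nu(r)$ be the number of $j$ with $a_j\leqslant r$. Put
$r_1=Re^{-2\tau^2}$, and choose $r_0$ to maximise $\nu(r)r^{-1/(2\tau)}$ over
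$r\geqslant r_1$. As $1\leqslant\nu\leqslant d$, we have
$r_1\leqslant r_0\leqslant r_1d^{2\tau}<R$.

Let $m=\nu(r_0)$. For $1\leqslant i\leqslant d-m$ we have $a_{m+i}>r_0$ and
$\nu(a_{m+i})\geqslant m+i$. The choice of $r_0$ then gives
\[
\frac{a_{m+i}}{r_0}\geqslant\Big(1+\frac im\Big)^{2\tau}
\geqslant1+\frac{2\tau i}{m},
\]
and therefore
\[
\sum_{j>m}\frac{r_0}{a_j-r_0}\leqslant\frac{m}{2\tau}(1+\log d)<\frac m2.
\]
Choose $r$ slightly larger than $r_0$, so that $r<R$, $r<a_j$ for $j>m$, and
$\sum_{j>m}r/(a_j-r)<m/2$.

Now let $|z|=r$, and write $q=zp'(z)/p(z)=\sum_jz/(z-\alpha_j)$. The term with
$j=1$ is equal to $1$. The terms with $2\leqslant j\leqslant m$ have real part
greater than $\frac12$, and those with $j>m$ have modulus at most $r/(a_j-r)$.
Thus
\[
\operatorname{Re}q>1+\frac{m-1}2-\frac m2=\frac12.
\]
This is equivalent to $|1-1/q|<1$. As $N(z)=z(1-1/q)$, we conclude that
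$|N(z)|<r$, and so the disc $\{|z|<r\}$ is a trap.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ahlfors}
L. V. Ahlfors, \emph{Conformal invariants: topics in geometric function theory}
(McGraw-Hill, New York, 1973).

\bibitem{BC}
A. F. Beardon and T. K. Carne, `Euclidean and hyperbolic lengths of images of
arcs', arXiv:0711.0219 (2007).

\bibitem{BAS}
T. Bilarev, M. Aspenberg and D. Schleicher, `On the speed of convergence of
Newton's method for complex polynomials', \emph{Math. Comp.} 85 (2016),
693--705.

\bibitem{HSS}
J. Hubbard, D. Schleicher and S. Sutherland, `How to find all roots of complex
polynomials by Newton's method', \emph{Invent. Math.} 146 (2001), 1--33.

\bibitem{Keogh}
F. R. Keogh, `A property of bounded schlicht functions', \emph{J. London Math.
Soc.} 29 (1954), 379--382.

\bibitem{KMS}
M.-H. Kim, M. Martens and S. Sutherland, `Geometry of polynomials and
root-finding via path-lifting', \emph{Nonlinearity} 31 (2018), 414--457.

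\bibitem{Pan}
V. Y. Pan, `Univariate polynomials: nearly optimal algorithms for numerical
factorization and root-finding', \emph{J. Symbolic Comput.} 33 (2002),
701--733.

\bibitem{Prz}
F. Przytycki, `Remarks on the simple connectedness of basins of sinks for
iterations of rational maps', \emph{Dynamical systems and ergodic theory},
Banach Center Publ. 23 (PWN, Warsaw, 1989), 229--235.

\bibitem{Sch1}
D. Schleicher, `On the number of iterations of Newton's method for complex
polynomials', \emph{Ergodic Theory Dynam. Systems} 22 (2002), 935--945.

\bibitem{Sch2}
D. Schleicher, `On the efficient global dynamics of Newton's method for complex
polynomials', \emph{Nonlinearity} 36 (2023), 1349--1377; arXiv:1108.5773.

\bibitem{Shi}
M. Shishikura, `The connectivity of the Julia set and fixed points',
\emph{Complex dynamics: families and friends} (A K Peters, Wellesley, MA,
2009), 257--276.

\bibitem{Smale}
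S. Smale, `The fundamental theorem of algebra and complexity theory',
\emph{Bull. Amer. Math. Soc. (N.S.)} 4 (1981), 1--36.

\end{thebibliography}

\end{document}
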